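\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\qbinom}{\genfrac{[}{]}{0pt}{}}

\title{A local--global principle for designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the existence problem for designs in all sufficiently symmetric finite structures. Consider a vertex- or edge-transitive hypergraph with edges of bounded size, whose automorphism group has boundedly many orbits on tuples of each length. Under a mild growth condition, we prove that it has a perfect matching if and only if an explicit linear system has a nonnegative real solution and a compatible integer solution. No geometry is assumed, and codegrees may be as large as degrees. The existence of designs and the existence of subspace designs are special cases.
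\end{abstract}
\maketitle

\section{Introduction}

Steiner asked in the 19th century when the $r$-subsets of an $n$-set can be covered exactly once by $s$-subsets. For large $n$, the answer is that the obvious divisibility conditions suffice. This was proved by Wilson \cite{Wil75} for $r=2$ and by Keevash \cite{Kee14} in general, and further proofs appear in \cite{GKLO23,DP24,Kee24}.

The theory has since been extended one setting at a time. Keevash \cite{Kee18} treated designs on sets with extra data, such as colours, orders and resolutions. Keevash, Sah, and Sawhney \cite{KSS22} replaced sets by vector spaces. They constructed $(n,s,r)_q$-designs, that is, families of $s$-dimensional subspaces of $\mb F_q^n$ covering each $r$-dimensional subspace exactly once. (For $(s,r)=(3,2)$, explicit bounds on $n$ were recently given in \cite{QSTS}.) They also conjectured informally that the extensions in \cite{Kee18} carry over to vector spaces, subject to lattice conditions, and left the precise statement open. In polar spaces, Wei{\ss} \cite{Wei25} obtained designs of large index by the method of Kuperberg, Lovett, and Peled \cite{KLP17}.

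Each of these problems asks for an exact cover by the edges of a hypergraph which has bounded edge size and a group of automorphisms with few orbits. We show that these features are enough for an existence theorem. Write $G_a$ for the pointwise stabilizer of a tuple $a$ in a group $G$.

\begin{definition}
Let $k\in\mb N$ and $\Phi\colon\mb N\to\mb N$. A \emph{$(k,\Phi)$-instance} consists of a hypergraph $H$ on $N$ vertices, a group $G$ of automorphisms of $H$, and a $G$-invariant partition of the vertices into \emph{clusters}, such that:
\begin{itemize}
\item all edges and clusters have size at most $k$;
\item for each $\ell$, the group $G$ has at most $\Phi(\ell)$ orbits on $\ell$-tuples of vertices.
\end{itemize}
It is \emph{$C$-separated} if $N\ge C$ and $|G_uv|\ge(\log N)^C$ whenever $u$ and $v$ lie in a common edge but in different clusters.
\end{definition}

Clusters collect vertices that nearly determine each other, and they carry obstructions of their own. For example, let us try to decompose the complete multigraph $7K_n$ into copies of a double edge together with a disjoint triple edge. There is a fractional solution, and there is an integral one if $n$ is large and $5\mid\binom n2$. But the seven copies of a pair can only be split as $2+2+3$, so there is no decomposition. The following system takes such obstructions into account.

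\begin{definition}
A \emph{pattern} of a cluster $X$ is a family $P$ of disjoint nonempty subsets of $X$ such that $X\setminus\bigcup P$ is a disjoint union of edges. The \emph{local system} has an unknown $w(P)$ for each pattern of each cluster, and an unknown $w(e)$ for each edge not contained in a cluster. Its equations are
\begin{equation}\label{eq:local}
\sum_{P\text{ a pattern of }X}w(P)=1,\qquad\sum_{e\colon e\cap X=S}w(e)=\sum_{P\ni S}w(P)
\end{equation}
for all clusters $X$ and all nonempty $S\subseteq X$. The instance is \emph{locally solvable} if \eqref{eq:local} has a nonnegative real solution, and an integer solution which vanishes wherever the real one does.
\end{definition}

This is the combined linear and affine relaxation of \cite{BGWZ20}. A perfect matching gives a $\{0,1\}$-valued solution, so local solvability is necessary. Our main theorem is the converse.

\begin{theorem}\label{thm:main}
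Fix $k,\Phi$, and let $C\ge C_{\ref{thm:main}}(k,\Phi)$. A $C$-separated $(k,\Phi)$-instance in which $G$ is transitive on vertices or on edges has a perfect matching if and only if it is locally solvable.
\end{theorem}

Transitivity serves only to keep the real solution away from zero, and can be replaced by that assumption.

\begin{theorem}\label{thm:general}
Fix $k,\Phi$ and $\delta>0$, and let $C\ge C_{\ref{thm:general}}(k,\Phi,\delta)$. Suppose that the local system of a $C$-separated $(k,\Phi)$-instance has a $G$-invariant nonnegative solution $w$ whose sum over each orbit of unknowns is either $0$ or at least $\delta N$. If it also has an integer solution supported on $\supp w$, then $H$ has a perfect matching.
\end{theorem}

\begin{remark}
The orbit condition holds for objects of bounded size in a set, in a vector space or polar space over a fixed finite field, and in a free module over a fixed finite ring. It is preserved by products and wreath products. In particular, for complete hosts Theorem~\ref{thm:general} gives a precise form of the conjecture in \cite{KSS22}. Even for sets it goes beyond \cite{Kee18}, whose general theorem concerns ``elementary'' problems, where there is no choice of pattern.
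\end{remark}

When codegrees are small, the clusters can be single vertices and only the integer condition remains. We then get an exact form of the Pippenger--Spencer theorem \cite{PS89}.

\begin{corollary}\label{cor:factor}
Fix $k\ge2$ and $\Phi$, and let $C\ge C_{\ref{cor:factor}}(k,\Phi)$. Let $H$ be a $D$-regular $k$-uniform hypergraph on $N\ge C$ vertices, with $D\ge1$ and all codegrees at most $D/(\log N)^C$. Suppose that $H$ has an edge-transitive group of automorphisms with at most $\Phi(\ell)$ orbits on $\ell$-tuples for each $\ell$. The following are equivalent:
\begin{enumerate}
\item the all-ones vector is an integer combination of edges;
\item $H$ has a perfect matching;
\item the edges of $H$ can be partitioned into perfect matchings.
\end{enumerate}
\end{corollary}

For Steiner systems and subspace designs, (1) is equivalent to the usual divisibility conditions \cite{GJ73,Wil73,RCS89}. So we recover their existence \cite{Kee14,KSS22}, without using the results of those papers. The resolvability questions of \cite{KSS22} are another special case.

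\begin{corollary}\label{cor:baranyai}
Fix $q$ and $s\ge2$. Let $n$ be large, with $\qbinom{s-i}{r-i}_q\mid\qbinom{n-i}{r-i}_q$ for all $0\le i<r<s$. Then the $s$-spaces of $\mb F_q^n$ can be partitioned into $(n,s,s-1)_q$-designs, each of these into $(n,s,s-2)_q$-designs, and so on down to $(n,s,1)_q$-designs.
\end{corollary}

\subsection{New techniques: absorption without coordinates}
Earlier existence proofs use three facts about the specific problem: an explicit way to exchange edges, an explicit inverse for the incidence matrix, and control of the lattice generated by the edges. We derive substitutes for all three from the orbit condition. The inputs are the structure theory of Cherlin and Hrushovski \cite{CH03}, which relies on the classification of finite simple groups, and Tsankov's description \cite{Tsa12} of the unitary representations of oligomorphic groups. As we pass to a limit, our constants are ineffective.

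A second difficulty is that the incidence matrix need not have full rank. This rules out the reduction modulo a constant that bounds coefficients in \cite{KSS22,Kee24}. We bound them instead by solving a noisy decoding problem in the dual torus.

\section{Proof strategy}

The outer frame is that of \cite{DP24,Kee24}. We set aside a sparse reserve $R$ and an absorber for it. We cover almost all other vertices by a nibble, and cover the rest using vertices of $R$. The unused part of $R$ then satisfies the integer condition, and the absorber takes care of it.

\subsection{Exchanges}
Given a small configuration, we need a copy of its effect that lives on fresh vertices. We get one by doubling the configuration repeatedly, as in the definition of a box norm. The danger is that vertices in different copies are forced to coincide. Modularity of the limit structure excludes this.

\subsection{Bounded integral decomposition}
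We look for one sparse family of edges and pattern changes which generates every admissible subset of $R$, with polylogarithmic coefficients. A random family generates most of what is needed. By symmetry, it is no more likely to miss one edge than any other in the same orbit. A majority vote over independent families then repairs all the failures. The use of independent copies to fill gaps comes from \cite{KSS22}.

\subsection{Absorber and approximate cover}
We give each member of this family private substitutes for its vertices. Exchanges then turn a bounded integer solution into a matching. Away from the absorber we restore an exact fractional solution, in the spirit of the boosting in \cite{GKLO23}. Only after this do we choose the patterns there, at random.

\subsection{Possible future directions}
We do not know whether $(\log N)^C$ can be replaced by a constant. Nor do we know whether Corollary~\ref{cor:factor} holds with no bound on the number of orbits. That statement would include the Hall--Paige conjecture on complete mappings, whose known proofs are quite different.

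\subsection{Organization}
Section~\ref{sec:prelim} gives the setup. Sections~\ref{sec:exchange} and~\ref{sec:stable} contain the consequences of the structure theory. Section~\ref{sec:integral} proves the integral decomposition, Section~\ref{sec:absorber} builds the absorber, and Section~\ref{sec:approx} gives the approximate cover. The results stated above are deduced in Section~\ref{sec:final}.

\section{Preliminaries and setup}\label{sec:prelim}

\subsection{Setup}\label{sub:setup}
We will argue by contradiction, so we work with a sequence of objects and suppress its index. Fix a nonprincipal ultrafilter on the indices. All statements and asymptotics are meant along this ultrafilter, and implied constants may depend on the sequence. We identify sets with their indicator vectors.

Let $V$ be a set of size $N\to\infty$ on which a group $G$ acts, and put $L=\log N$. A vertex $v$ is \emph{large over} a tuple $a$ if $|G_av|=L^{\omega(1)}$; we then call the orbit $G_av$ large. Otherwise $|G_av|=L^{O(1)}$, and $v$ is \emph{small over} $a$.

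We are given the following $G$-invariant data: a partition of $V$ into clusters, a nonempty family of subsets of each cluster, called its patterns, a set $E$ of edges, and positive weights $w$ on the edges and patterns. (In the application, the elements of $V$ will be the sets $S$ in \eqref{eq:local}.) A \emph{selection} is a union of one pattern from each cluster. A \emph{switch} is a vector $P-P'$, where $P\ne P'$ are patterns of the same cluster; we give each switch weight $1$. Edges and switches are both called \emph{moves}. Let $\mc M\subseteq\mb Z^V$ be the set of moves, $\Lambda$ its integer span, and $\Lambda_{\mb R}$ its real span. We assume:
\begin{itemize}
\item[(S1)] $G$ has $O_\ell(1)$ orbits on $V^\ell$, for each $\ell$.
\item[(S2)] Clusters have size at most $k$, and edges have size between $2$ and $k$. Each vertex of an edge is large over each other vertex of that edge.
\item[(S3)] The patterns of each cluster have total weight $1$. Every vertex satisfies $w(v):=\sum_{e\ni v}w(e)=\sum_{P\ni v}w(P)>0$. Each orbit of edges or patterns has total weight $\Theta(N)$.
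\item[(S4)] Some selection, and hence every selection, lies in $\Lambda$.
\end{itemize}

\begin{proposition}\label{prop:main}
Under these assumptions, some selection is the vertex set of a matching.
\end{proposition}

Since $w(v)\le1$, (S3) shows that all vertex orbits have size $\Theta(N)$. It follows that $w(v)$ and $w(P)$ are $\Theta(1)$, and that each orbit of moves has weight $\Theta(N)$. Also $|G_uv|=\Theta(|G_vu|)$. We call $u,v$ \emph{far} if these orbits are large, and \emph{near} otherwise. Vertices in the same cluster are near. By (S2), the edges containing two given vertices have total weight $L^{-\omega(1)}$.

Put $p=L^{-c}$, where the constant $c$ is sufficiently large. The notation $\tO(\cdot)$ hides a power of $L$ whose exponent \emph{does not depend on $c$}. The exponent in $L^{O(1)}$ may depend on $c$. For $S\subseteq V$, let $\widehat S$ be the set of vertices near some member of $S$; thus $|\widehat{\{v\}}|=\tO(1)$. We write $\mb T=\mb R/\mb Z$, and $\|t\|$ for the distance from $t\in\mb T$ to $0$.

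\subsection{Concentration inequalities}
An event holds \emph{whp} if it has probability $1-N^{-\omega(1)}$, so we may take polynomial union bounds freely. We use the Chernoff bound in its adapted form: if $X_s\in[0,b]$ are revealed in turn, then with probability at least $1-e^{-L^2}$, either their conditional means sum to more than $\mu$, or $\sum X_s\le2\mu+bL^2$.

\begin{lemma}\label{lem:typical}
Give nonnegative weights to subsets of $V$ of bounded size, with total weight $L^{O(1)}$, so that the sets containing any one vertex have weight $L^{-\omega(1)}$. Let $W$ be a random set whose intersections with the clusters are independent. Whp the weight of the sets contained in $W$ is within $L^{-\omega(1)}$ of its mean.
\end{lemma}
\begin{proof}
The effects of the individual clusters are at most $L^{-\omega(1)}$ and sum to $L^{O(1)}$. So their squares sum to $L^{-\omega(1)}$, and McDiarmid's inequality applies.
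\end{proof}

\subsection{Boundedness}
Below, tuples have bounded length and $\theta\ge L^{-O(1)}$. A move is regarded as a tuple by taking all orderings of its support.

\begin{definition}
A set $S\subseteq V$ is \emph{$\theta$-sparse} if $|S\cap O|\le\theta|O|$ for every large orbit $O$ of $G_a$, for all tuples $a$ of length at most $k^3$.

Let $\mc A$ be a nonnegative weighting of tuples, for instance a multiset. For an orbit $\tau$ of pairs $(a,v)$ put $d_\tau=|G_av|$. The \emph{$\tau$-load} of $\mc A$ at $v$ is $d_\tau^{-1}\sum_{a\colon(a,v)\in\tau}\mc A(a)$. We call $\mc A$ \emph{$\theta$-bounded} if all loads are $L^{O(1)}$, and those with $d_\tau$ large are at most $\theta$. We call $\mc A$ \emph{light} if it is $\tO(p)$-bounded and the tuples containing any one vertex have weight $\tO(1)$.
\end{definition}

As $|G_uv|=\Theta(|G_vu|)$, a $\theta$-sparse set is $O(\theta)$-bounded.

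\begin{lemma}\label{lem:transfer}
Let $\mc A$ be $\theta$-bounded. For each $a$, let $\mu_a$ be a $G_a$-invariant measure on tuples, of mass $O(1)$. Then $\sum_a\mc A(a)\mu_a$ is $O(\theta)$-bounded. If the $\mu_a$ are measures on $V$ with point masses $L^{-\omega(1)}$, then $\sum_a\mc A(a)\mu_a(v)=O(\theta)$ for all $v$.
\end{lemma}
\begin{proof}
For the second claim, split the sum according to the orbit $\tau$ of $(a,v)$. Invariance gives $\mu_a(v)=O(1/d_\tau)$, so each $\tau$ with $d_\tau$ large contributes $O(\theta)$. Each other $\tau$ involves tuples of total weight $L^{O(1)}$, and so contributes $L^{-\omega(1)}$. With no assumption on point masses, the same argument bounds the sum by $L^{O(1)}$.

For the first claim, the $\tau$-load of $\mu_a$ is a $G_a$-invariant measure on $V$ with mass $O(1)$ and point masses $O(1/d_\tau)$. Apply the two bounds just proved.
\end{proof}

In particular, boundedness passes to subtuples. We will embed objects with the following random greedy process.

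\begin{lemma}\label{lem:greedy}
Let $(a_s)$ be a $\theta$-bounded sequence of tuples of length at most $k^3$. Let $\mu_s$ be a $G_{a_s}$-invariant probability measure on tuples whose entries are large over $a_s$. At each step declare a set of tuples of $\mu_s$-measure at least $\alpha$ to be allowed, where $\theta/\alpha^2=\tO(p)$. Choose $b_s$ in turn from $\mu_s$, conditioned to be allowed and to have all entries far from all earlier ones. Whp the conditioning event always has measure at least $\alpha/2$, and $\widehat S$ is $\tO(\theta/\alpha)$-sparse, where $S$ is the set of all entries.
\end{lemma}
\begin{proof}
Stop if the current set $\widehat S$ exceeds the claimed bound. Until then, a sample from $\mu_s$ meets $\widehat S$ with probability $\tO(\theta/\alpha)\le\alpha/2$. So the conditional law of $b_s$ is at most $2\mu_s/\alpha$. By Lemma~\ref{lem:transfer}, the conditional probabilities of using any given vertex sum to $O(\theta/\alpha)$. For a large orbit $O$, the increments of $|\widehat S\cap O|$ are therefore $\tO(1)$, with conditional means summing to $\tO(\theta/\alpha)|O|$. By Chernoff, whp we never stop.
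\end{proof}

\subsection{The limit structure}
Number the orbits of $G$ on each $V^\ell$ and treat them as relations. Let $\mathbf V$ and $\mathbf G$ be the ultraproducts of the structures $V$ and the groups $G$. By (S1), the types of $\ell$-tuples in $\mathbf V$ are the finitely many orbits of $\mathbf G$. So its theory has a unique countable model $V_\infty$.

An \emph{imaginary} is a class of an invariant equivalence relation on tuples. Such a relation is a finite union of types, so it is defined in $V$ as well. We write $\acl(a)$ for the set of imaginaries with finitely many conjugates over $a$, and call sets of this form \emph{closed}. For background on independence, see \cite{Wag00}.

In the language of \cite{CH03}, the structure $V_\infty$ is strongly quasifinite. We use the following consequences.

\begin{theorem}[{\cite[Theorems 2 and 7]{CH03}}]\label{thm:CH}\leavevmode
\begin{enumerate}
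\item Every finite subset of $V_\infty$ lies in a finite set $\Omega$ in which any two tuples of the same type are conjugate under a type-preserving permutation of $\Omega$.
\item The theory is supersimple of finite rank, and the independence theorem holds over closed sets.
\item Any two closed sets are independent over their intersection. Hence the lattice of closed sets is modular.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.3]{Tsa12}}]\label{thm:Tsa}
Every continuous unitary representation of $\Gamma=\operatorname{Aut}(V_\infty)$ is a sum of irreducible ones. Each irreducible one embeds in $\ell^2(\Gamma/\Gamma')$ for some open subgroup $\Gamma'$.
\end{theorem}

\section{Exchanges}\label{sec:exchange}

We first convert modularity into a counting statement.

\begin{lemma}\label{lem:count}
If $v$ is far from a vertex $d$, and $\acl(v)\cap\acl(a)\subseteq\acl(d)$, then $v$ is large over $a$.
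\end{lemma}
\begin{proof}
By finiteness of rank, $\acl(v)\cap\acl(a)=\acl(\beta)$ for some imaginary $\beta$. Since $|G_d\beta|=O(1)$, we have $|G_\beta v|=\Omega(|G_dv|)$, which is large.

Choose $a_1,a_2$ uniformly and independently from $G_\beta a$. They have the same type over $\acl(\beta)$ with probability $\Omega(1)$, as there are finitely many such types. They are independent over $\beta$ with probability $1-o(1)$. Indeed, a subset of $G_\beta a$ that forks over $\beta$ has arbitrarily many $G_\beta$-translates covering each point boundedly often, so its density is $o(1)$.

Now $v$ and $a$ are independent over $\beta$. So when both events occur, the independence theorem gives $v'$ such that $(v',a_1)$ and $(v',a_2)$ both lie in $G_\beta(v,a)$. The expected number of such $v'$ is $|G_{\beta,a}v|^2/|G_\beta v|$. Therefore $|G_av|^2=\Omega(|G_\beta v|)$.
\end{proof}

\begin{proposition}\label{prop:box}
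Let $a$ be a tuple of distinct vertices, and let $d_1,\dots,d_t$ be entries of $a$, each far from all other entries. There are conjugates $a_I$ of $a$, for $I\subseteq[t]$, with $a_\emptyset=a$ and the following properties. Here $v_I$ denotes the copy in $a_I$ of an entry $v$.
\begin{itemize}
\item We have $(d_i)_I=(d_i)_{I\triangle\{i\}}$ for all $i$ and $I$.
\item If some $j\in I\triangle I'$ has $d_j\ne v$, then $v_{I'}$ is large over $a_I$.
\end{itemize}
\end{proposition}
\begin{proof}
We work in $\mathbf V$. Let $A_0=a$. Given $A_{j-1}=(a_I)_{I\subseteq[j-1]}$, write $A_{j-1}(v)$ for the set of copies of $v$ in it, and put $F=\acl(A_{j-1}(d_j))$. Take $A'$ with the same type as $A_{j-1}$ over $F$ and independent from it over $F$. Label its members $a_{I\cup\{j\}}$, and let $A_j=(A_{j-1},A')$. The first property is clear.

We claim that
\begin{equation}\label{eq:box}
\acl(A_j(v))\cap\acl(a_I)=\acl(v_I)\qquad\text{for all entries }v\text{ and all }I\subseteq[j].
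\end{equation}
This is trivial for $j=0$. For the inductive step, let $Y,Y',Q,Q'$ be the closures of $A_{j-1}$, $A'$, $A_{j-1}(v)$ and $A'(v)$, respectively. Then $Y\cap Y'=F$. The copying map fixes $F$ pointwise, so $Q'\cap Y=Q'\cap F=Q\cap F$. The modular law gives
\[(Q\vee Q')\cap Y=Q\vee(Q'\cap Y)=Q.\]
Likewise $(Q\vee Q')\cap Y'=Q'$. Now \eqref{eq:box} follows from the inductive hypothesis in the appropriate half.

For the second property, take the largest $j\in I\triangle I'$ with $d_j\ne v$. By the first property we may assume that $I$ and $I'$ agree above $j$. Passing to a conjugate, we may then assume that $I,I'\subseteq[j]$. Since $a_I$ and $a_{I'}$ lie in opposite halves of $A_j$, \eqref{eq:box} gives
\[\acl(v_{I'})\cap\acl(a_I)\subseteq\acl(A_j(d_j))\cap\acl(a_{I'})=\acl((d_j)_{I'}).\]
As $v_{I'}$ is far from $(d_j)_{I'}$, Lemma~\ref{lem:count} finishes the proof.
\end{proof}

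\section{Inversion and stability}\label{sec:stable}

Let $\partial\colon\mb R^{\mc M}\to\mb R^V$ be the matrix whose columns are the moves. Put $T=\partial\operatorname{diag}(w)\partial^\intercal$. This matrix is positive semidefinite, its image is $\Lambda_{\mb R}$, and its absolute row sums are $O(1)$.

\begin{lemma}\label{lem:gap}
Every nonzero eigenvalue of $T$ is $\Omega(1)$.
\end{lemma}
\begin{proof}
Suppose $Z\subseteq\mb C^V$ is an eigenspace with eigenvalue $0<\lambda=o(1)$. Let $\alpha$ be the orthogonal projection onto $Z$, scaled so that $\max_{v}\|\alpha(v)\|_2=1$. Taking traces gives
\[\sum_{m\in\mc M}w(m)\|\alpha(m)\|_2^2=\lambda\sum_v\|\alpha(v)\|_2^2=o(N).\]
Hence $\|\alpha(m)\|_2=o(1)$ for every move. We will perturb $\alpha$ so that it vanishes on all moves.

The limit of $\langle\alpha(u),\alpha(v)\rangle$ depends only on the type of $(u,v)$. It is a positive semidefinite invariant kernel on $V_\infty$, and so defines a unitary representation of $\operatorname{Aut}(V_\infty)$. The commutant is finite-dimensional, as there are finitely many types of pairs. By Theorem~\ref{thm:Tsa}, there are a finite union $Y$ of orbits of imaginaries and an equivariant map $\phi\colon V_\infty\to\ell^2(Y)$ whose inner products are given by this kernel. The stabilizer of $v$ has finitely many orbits on $Y$, so $\phi(v)$ has finite support. Thus $\phi$ is specified by finitely many types and coefficients. The same data define $\phi$ on $\mathbf V$ and on $V$, with the same inner products. In particular, its linear extension has $\phi(m)=0$ for all moves.

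Let $\mathbf Z$ be the Hilbert space ultraproduct of the spaces $Z$. The assignment $\phi(v)\mapsto\alpha(v)$ is an isometry on the closed span of $\phi(\mathbf V)$. Extending by zero on the orthogonal complement, we get a $\mathbf G$-equivariant map $\psi\colon\ell^2(\mathbf Y)\to\mathbf Z$. Take one $y$ in each orbit of $\mathbf Y$, and represent $\psi(y)$ by vectors $\zeta\in Z$. As $\psi(y)$ is fixed by all of $\mathbf G_y$, we have $\max_{g\in G_y}\|g\zeta-\zeta\|_2=o(1)$. So we may replace $\zeta$ by its average over $G_y$. This gives equivariant linear maps $\psi'\colon\mb C^Y\to Z$ on the finite structures, with limit $\psi$.

The map $\alpha'=\psi'\phi$ vanishes on all moves, and $\|\alpha'(v)-\alpha(v)\|_2=o(1)$ for all $v$. Since the span of the moves contains $Z$, we have $\sum_v\langle\alpha'(v),\alpha(v)\rangle=\operatorname{tr}(\alpha'\alpha)=0$. Therefore $\sum_v\|\alpha'(v)-\alpha(v)\|_2^2\ge\sum_v\|\alpha(v)\|_2^2=\Omega(N)$, a contradiction.
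\end{proof}

\begin{proposition}\label{prop:inverse}
There is a $G$-equivariant matrix $B\colon\mb R^V\to\mb R^{\mc M}$ such that $\partial Bz=z$ for $z\in\Lambda_{\mb R}$, and
\[\sum_v|B(m,v)|=O(w(m)),\qquad\sum_m|B(m,v)|=O(1).\]
\end{proposition}
\begin{proof}
The matrices commuting with $G$ form an algebra of bounded dimension, so $T$ has $O(1)$ distinct eigenvalues. Let $f(t)=t^{-1}(1-\prod_\lambda(1-t/\lambda))$, where the product is over the nonzero ones. By Lemma~\ref{lem:gap}, this polynomial has bounded degree and coefficients. So the symmetric matrix $f(T)$ has absolute row sums $O(1)$, and it inverts $T$ on $\Lambda_{\mb R}$. Take $B=\operatorname{diag}(w)\partial^\intercal f(T)$.
\end{proof}

\begin{lemma}\label{lem:short}
The kernel of $\partial$ is spanned by integer vectors of $\ell^1$-norm $O(1)$.
\end{lemma}
\begin{proof}
Take $\Omega$ as in Theorem~\ref{thm:CH}(1), containing a tuple of each type of length $2k$, and fix a copy of it in $V$. Let $K_0$ be the span of the kernel vectors that use only moves inside a single $G$-translate of $\Omega$. It is enough to show that the orthogonal projection $\Pi$ onto $\ker\partial\cap K_0^\perp$ is zero.

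Let $m$ be a move whose support $a$ lies in $\Omega$, and let $y$ be the column of $\Pi$ indexed by $m$. Then $y$ is $G_a$-invariant. Since $y\perp K_0$, there is $\rho\in\mb R^\Omega$ with $y(m')=\rho\cdot m'$ for all moves $m'$ inside $\Omega$. Average $\rho$ over the type-preserving permutations of $\Omega$ that fix $a$. Now $\rho(v)$ depends only on the type of $(a,v)$, so $\rho$ extends to a $G_a$-invariant function on $V$. Every $G_a$-orbit of moves has a member inside $\Omega$, so $y=\partial^\intercal\rho$. As $y\in\ker\partial$, we get $y=0$. Every move is conjugate to such an $m$, so $\Pi=0$.
\end{proof}

\begin{proposition}\label{prop:stable}
Let $\eps>0$ be at most a sufficiently small constant. If $\eta\in\mb T^V$ satisfies $\|\eta\cdot m\|\le\eps$ for all moves $m$, then $\eta=\eta_0+\rho$, where $\eta_0$ annihilates $\Lambda$, and $\rho\in\mb R^V$ has $\|\rho\|_\infty=O(\eps)$.
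\end{proposition}
\begin{proof}
Let $t(m)\in[-\eps,\eps]$ represent $\eta\cdot m$. For each vector $y$ given by Lemma~\ref{lem:short}, the number $t\cdot y$ is an integer of size $O(\eps)$, hence zero. So $t\perp\ker\partial$. Put $\rho=B^\intercal t$. Since $\partial Bm=m$, we get $\rho\cdot m=t\cdot Bm=t(m)$.
\end{proof}

\section{Bounded integral decomposition}\label{sec:integral}

The aim of this section is the following statement.

\begin{proposition}\label{prop:integral}
Let $R$ be $\tO(p)$-sparse. There is a light multiset $\mc Q$ of moves such that every subset of $R$ lying in $\Lambda$ is an integer combination of the members of $\mc Q$ with coefficients $\tO(1)$.
\end{proposition}

\subsection{Random projections}
Let $J=2\lceil L^2\rceil$. Independently for each $j\in[J]$, make the following choices. Let $W_j$ contain each vertex independently with probability $p$. Independently for each $v$, choose an edge $e_v^j\ni v$ with $e_v^j\setminus\{v\}\subseteq W_j$, with probability proportional to $w(e)p^{1-|e|}$. By Lemma~\ref{lem:typical}, whp each normalizing sum is $w(v)+o(1)=\Omega(1)$. Define a linear map by
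\[\pi_j(v)=v-e_v^j.\]
(If there is no such edge, put $\pi_j(v)=0$; we discard these outcomes at the end.) Then $\pi_j(z)$ is supported on $W_j$, and $\pi_j(\Lambda)\subseteq\Lambda$. Let $W=R\cup\bigcup_jW_j$.

\begin{lemma}\label{lem:project}
Let $Z$ be a light weighting of $V$, independent of the choices with index $j$. Whp the family which gives weight $Z(v)$ to $e^j_v$, for each $v$, is light.
\end{lemma}
\begin{proof}
Fix a vertex and an orbit $\tau$ with $d_\tau$ large. Let $f(e)=O(1/d_\tau)$ be the $\tau$-load of a single edge $e$ at that vertex. Given a typical $W_j$, the expected load of our family is at most a constant times
\[\sum_v\sum_{e\ni v}Z(v)w(e)f(e)p^{1-|e|}\,1[e\setminus\{v\}\subseteq W_j].\]
This sum has mean $\tO(p)$ by Lemma~\ref{lem:transfer}, and is whp $\tO(p)$ by Lemma~\ref{lem:typical}. The remaining loads have expectation $L^{O(1)}$, as one sees by dropping the indicator.

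Similarly, the expected weight of the edges $e_v^j$ containing a given vertex $u\ne v$ is at most a constant times
\[p^{-1}\sum_{v\ne u}\sum_{e\ni u,v}Z(v)w(e)p^{2-|e|}\,1[e\setminus\{u,v\}\subseteq W_j].\]
By the second part of Lemma~\ref{lem:transfer} and by Lemma~\ref{lem:typical}, this is whp $p^{-1}\tO(p)=\tO(1)$. Apply Chernoff to the choice of the edges.
\end{proof}

\subsection{Generators and real solutions}
A \emph{test} is a vertex or a move. For $i\ne j$, put
\[x_{ij}(v)=\pi_i(v)-\pi_j(v),\qquad x_{ij}(m)=\pi_i(m).\]
A random test is obtained by choosing an orbit of tests uniformly, and then a uniform member of it. We define a multiset $\mc X$ of \emph{generators}, of three kinds.
\begin{itemize}
\item[(i)] For each ordered pair $i\ne j$, take $x_{ij}(t)$ for $\lceil pNL\rceil$ independent random tests $t$.
\item[(ii)] Take $e_u^j$ for $u\in R$ and all $j$, and also for $u\in W_i$ and all $j\ne i$.
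\item[(iii)] For each of $(Z,j)=(R,1),(W_1,2),(W_2,1)$, put $\nu(m)=\sum_{v\in Z}|B(m,v)|$. Take $n_m$ copies of $\pi_j(m)$, where the $n_m$ are independent unbiased roundings of $\kappa L^3\nu(m)$ to adjacent integers.
\end{itemize}
To specify $\kappa$, note that $\nu$ is light by Proposition~\ref{prop:inverse} and Lemma~\ref{lem:transfer}. So Lemma~\ref{lem:project} gives a deterministic $1\le\kappa=\tO(1)$ such that whp
\begin{equation}\label{eq:kappa}
\sum_m\nu(m)|\pi_j(m)(u)|\le\kappa\qquad\text{for all }u.
\end{equation}

Each generator lies in $\Lambda\cap\mb Z^W$, has $\ell^1$-norm at most $k^2$, and is by definition a signed sum of at most $k+1$ moves. Let $\mc Q$ be the multiset of all these moves. Whp $\mc Q$ is light. Indeed, a random test has expected loads $O(1/N)$. So by Chernoff the sampled tests, the moves sampled in (iii), and the sets $W_i$ are light. The other members of $\mc Q$ come from $O(J^2)$ applications of Lemma~\ref{lem:project}.

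\begin{lemma}\label{lem:real}
With probability $1-o(1)$, every $z\in\Lambda_{\mb R}\cap[-1,1]^R$ is a real combination of generators with coefficients $O(1)$.
\end{lemma}
\begin{proof}
Fix $(Z,j)$ as in (iii), and put $K=\kappa L^3$ and $\xi_m=K\nu(m)-n_m$. By symmetrization and the contraction principle \cite[Chapters 4 and 6]{LT91},
\[\mb E\sup_{\|\rho\|_1\le1}\sum_m\xi_m|\rho\cdot\pi_j(m)|=O\Big(\mb E\Big\|\sum_m\pm\xi_m\pi_j(m)\Big\|_\infty\Big),\]
where the signs are random. In each coordinate the summands are at most $k$, and by \eqref{eq:kappa} their total variance is at most $kK\kappa$. By Bernstein's inequality, the right side is $O(\sqrt{K\kappa L}+L)=o(K)$. So with probability $1-o(1)$ the supremum is at most $K/2$.

Let $z\in\Lambda_{\mb R}\cap[-1,1]^Z$. Then $\pi_j(z)=\sum_m(Bz)(m)\pi_j(m)$ and $|Bz|\le\nu$. Hence for every $\rho\in\mb R^V$,
\[|\rho\cdot\pi_j(z)|\le\sum_m\nu(m)|\rho\cdot\pi_j(m)|\le K^{-1}\sum_mn_m|\rho\cdot\pi_j(m)|+\|\rho\|_1/2.\]
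By convex separation, $\pi_j(z)$ is a combination of generators of kind (iii), with coefficients at most $1$, plus a vector $z'$ with $\|z'\|_\infty\le1/2$. Necessarily $z'$ lies in $\Lambda_{\mb R}$ and is supported on $W_j$. Also $z-\pi_j(z)=\sum_vz(v)e_v^j$ uses generators of kind (ii). Start with $Z=R$, alternate between $W_1$ and $W_2$, and sum the geometric series.
\end{proof}

\subsection{A decoding problem}
Let $A$ be the matrix whose columns are the generators. Let $\Pi$ be the orthogonal projection of $\mb R^{\mc X}$ onto $\ker A$. Fix a small constant $\eps>0$ and put $\sigma=\eps/L$. Let $\xi\in\mb T^V$ be uniform, and let $g\in\mb R^{\mc X}$ have independent $\mc N(0,\sigma^2)$ entries. We observe
\[o=A^\intercal\xi+g\in\mb T^{\mc X},\]
and wish to recover $\Pi g$.

For each $i\ne j$, let $\xi_{ij}$ be uniform among the points of $\mb T^V$ with $\|\xi_{ij}\cdot x-o_x\|\le\eps$ for all generators $x$ of kind (i) belonging to $(i,j)$. If this set is null, let $\xi_{ij}$ be uniform in $\mb T^V$. Call $\xi'\in\mb T^V$ \emph{plausible} if:
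\begin{itemize}
\item $\|\xi'\cdot x-o_x\|\le\eps$ for every generator $x$;
\item for every test $t$, we have $\|(\xi'-\xi_{ij})\cdot x_{ij}(t)\|\le4\eps$ for all but a $1/(10k)$ proportion of the pairs $(i,j)$.
\end{itemize}

\begin{lemma}\label{lem:plausible}
Whp, over all the choices above, $\xi$ is plausible and $\|g\|_\infty<\eps$.
\end{lemma}
\begin{proof}
The bound on $g$ is immediate and gives the first condition. Fix $(i,j)$. The vectors $x_{ij}(t)$ are supported on $W_i\cup W_j$, which whp has $O(pN)$ elements. Take an $\eps/k^2$-net of $\mb T^{W_i\cup W_j}$ in the supremum norm, of size $e^{O(pN)}$. Suppose a point of the net has value of norm more than $3\eps$ on $x_{ij}(t)$ with probability at least $L^{-1/2}$, for a random test $t$. The chance that no sampled test witnesses this is at most $e^{-pN\sqrt L}$. So whp every such point has a witness.

The difference $\eta=\xi_{ij}-\xi$ has $\|\eta\cdot x\|\le2\eps$ on the sample. Rounding $\eta$ to the net shows that $\|\eta\cdot x_{ij}(t)\|\le4\eps$ outside a set of tests of measure $L^{-1/2}$. (This is the Occam argument of \cite{BEHW87}.)

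The conditional law of $\eta$ does not depend on $\xi$, and the joint law of $(\pi_i,\pi_j,\eta)$ is $G$-invariant. Each orbit of tests has measure $\Omega(1)$. Hence for every \emph{fixed} test $t$, the event $\|\eta\cdot x_{ij}(t)\|>4\eps$ has probability $o(1)$. These events are independent for disjoint pairs. Partition the ordered pairs into perfect matchings of $[J]$, apply Chernoff in each, and take a union bound over $t$.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $\eta$ be the difference of two plausible points. On $W$ we can write $\eta=\eta_0+\rho$, where $\eta_0$ annihilates $\Lambda$, and $\rho$ is real with $\|\rho\|_\infty=O(\eps)$.
\end{lemma}
\begin{proof}
For each test, $\|\eta\cdot x_{ij}(t)\|\le8\eps$ for all but a $1/(5k)$ proportion of pairs. So for each vertex $v$ there is an index $j(v)$ such that $\widetilde\eta(v):=\eta\cdot\pi_{j(v)}(v)$ is within $8\eps$ of $\eta\cdot\pi_i(v)$ for all but $J/(5k)$ indices $i$. For each move $m$, we have $\|\eta\cdot\pi_i(m)\|\le8\eps$ for all but $J/(5k)$ indices $i$.

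Choosing an index that works for $m$ and for all its vertices, we get $\|\widetilde\eta\cdot m\|\le8(k+1)\eps$. Thus Proposition~\ref{prop:stable} applies to $\widetilde\eta$. Finally, if $u\in W$ then $u-\pi_i(u)$ is a generator for all but at most one $i$. Hence $\|\eta(u)-\widetilde\eta(u)\|\le10\eps$.
\end{proof}

\subsection{Rounding}
The next lemma combines the link between decoding and smoothing from \cite{CDLP13} with a Gaussian estimate in the style of Banaszczyk \cite{Ban93}.

\begin{lemma}\label{lem:round}
Fix $A$, and suppose that a randomized rule recovers $\Pi g$ from $o$ with probability at least $0.9$. Then every point of $\ker A$ is within $\ell^\infty$-distance $O(\sigma^{-1}\log|\mc X|)$ of the lattice $\mc L=\ker A\cap\mb Z^{\mc X}$.
\end{lemma}
\begin{proof}
The dual of $\mc L$ in $\ker A$ is $\mc L^\ast=\Pi\mb Z^{\mc X}$. Given $g$, the observation is uniform on a coset of $A^\intercal\mb T^V$, and this coset is determined by $\Pi g$ modulo $\mc L^\ast$. The best guess for a Gaussian vector from its residue is the shortest representative. So $\Pi g$ lies in the Voronoi cell $\mc V$ of $\mc L^\ast$ with probability at least $0.9$.

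By central symmetry, $\mb P[\Pi g\in\mc V+t]\ge e^{-|t|^2/2\sigma^2}\mb P[\Pi g\in\mc V]$, where $|\cdot|$ is the Euclidean norm. Summing gives $\sum_{t\in\mc L^\ast\setminus0}e^{-|t|^2/2\sigma^2}\le1/9$. By Poisson summation, the function
\[f(x)=\sum_{y\in\mc L+x}e^{-2\pi^2\sigma^2|y|^2}\]
varies by a factor of at most $5/4$ on $\ker A$.

Choose $y\in\mc L+x$ with probability proportional to its term in $f(x)$. Fix a coordinate $i$, and let $u$ be $\sigma^{-1}$ times the image under $\Pi$ of the $i$th unit vector. Completing the square,
\[\mb E\,e^{\pm4\pi^2\sigma y_i}=e^{2\pi^2\sigma^2|u|^2}f(x\mp u)/f(x)=O(1).\]
By Markov's inequality and a union bound, some such $y$ has $\|y\|_\infty=O(\sigma^{-1}\log|\mc X|)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:integral}]
Fix the projections and generators so that $\mc Q$ is light, Lemma~\ref{lem:real} holds, and Lemma~\ref{lem:plausible} holds with conditional probability at least $0.9$.

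Given $o$, pick any plausible $\xi'$, if there is one. When the conclusion of Lemma~\ref{lem:plausible} holds, Lemma~\ref{lem:unique} shows that $o-A^\intercal\xi'$ is congruent to $g+A^\intercal\rho$ modulo $1$, for some real $\rho$. This real vector has entries $O(\eps)$, so we can read it off exactly. Its image under $\Pi$ is $\Pi g$. Thus Lemma~\ref{lem:round} applies.

Let $z\in\Lambda$ be a subset of $R$. Lemma~\ref{lem:real} gives a real $y_0$ with $Ay_0=z$ and $\|y_0\|_\infty=O(1)$. We claim that there is also an integer $y_1$ with $Ay_1=z$. By duality, it is enough to show that every $\eta\in\mb T^V$ annihilating the generators annihilates $z$. With the same noise, $\xi$ and $\xi+\eta$ give the same observation. Each is plausible with probability at least $0.9$, so in some outcome both are. Write $\eta=\eta_0+\rho$ as in Lemma~\ref{lem:unique}. The vector $A^\intercal\rho$ is integral with entries $O(\eps)$, so it is zero. Hence $\eta\cdot z=\rho\cdot Ay_0=0$, which proves the claim.

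By Lemma~\ref{lem:round}, we can add a member of $\mc L$ to $y_1$ to bring it within $O(L^2)$ of $y_0$. Expanding the generators into moves completes the proof.
\end{proof}

\section{The absorber}\label{sec:absorber}

We write $V(M)$ for the sum of the edges of a matching $M$.

\begin{proposition}\label{prop:absorber}
There are a $\tO(p)$-sparse union $F$ of clusters, a selection $U_F$ on these clusters, sets $R_0\subseteq R$, and a matching $M_\emptyset$, with the following properties.
\begin{enumerate}
\item For each vertex $v$, the edges $e\ni v$ with $e\setminus\{v\}\subseteq R_0$ have weight $\Omega(p^{k-1})$.
\item $R$ is the vertex set of a matching. The sets $R$ and $V(M_\emptyset)$ are disjoint subsets of $U_F$.
\item For each $Y\subseteq R$ with $Y\in\Lambda$, there are a matching $M_Y$ and a selection $U_F'$ on $F$ such that $V(M_Y)=Y+V(M_\emptyset)+U_F'-U_F$.
\end{enumerate}
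\end{proposition}
\begin{proof}
A \emph{random edge through} $v$ means one chosen with probability $w(e)/w(v)$.

\emph{The reserve.} Choose each cluster with probability $p$, and give each chosen cluster a $w$-random pattern. Let $R_0$ be the union of these patterns. Whp (1) holds, by Lemma~\ref{lem:typical}, and $\widehat R_0$ is $\tO(p)$-sparse, by Chernoff. Use Lemma~\ref{lem:greedy} to choose an edge through each vertex of $R_0$, with its other vertices outside $\widehat R_0$. These edges form a matching. Its vertex set $R$ has $\widehat R$ $\tO(p)$-sparse. Take $\mc Q$ from Proposition~\ref{prop:integral}, and let the integer $K=\tO(1)$ bound the coefficients there.

\emph{Tokens and clones.} A \emph{token} at $v$ is a set $f\setminus\{v\}$, where $f$ is an edge through $v$. A \emph{clone} at $v$ is obtained by taking an \emph{inner} edge $f$ through $v$ and an \emph{outer} edge $f_u$ through each $u\in f\setminus\{v\}$; the clone is the set $\bigcup_u(f_u\setminus\{u\})$. Modulo $\Lambda$, a token equals $-v$ and a clone equals $v$. We call both \emph{pieces}. To sample a piece, take random edges, and condition on all vertices involved being pairwise far. This event has probability $1-o(1)$.

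For each $m\in\mc Q$, take $2K$ copies of $m$ and $K$ copies of $-m$. Give each copy its own clone at every vertex where it has entry $1$, and its own token at every vertex where it has entry $-1$. Choose the pieces, with their edges, one at a time by Lemma~\ref{lem:greedy}. We allow only new vertices that are far from $R$ and from $\supp m$, so we can take $\alpha=1/2$.

For $h\le k$, consider all tuples formed by a move of $\mc Q$ and $h$ pieces at its vertices, together with their edges. Whp this family is $\tO(p)$-bounded, by induction on $h$. Indeed, each step of the process extends $\tO(1)$ such tuples, and each tuple is extended at $\tO(1)$ steps. The conditional law of a piece at $v$ is at most four times a $G_v$-invariant probability measure. So Lemma~\ref{lem:transfer} and Chernoff give the inductive step.

\emph{Configurations.} We consider two kinds of configuration. The first consists of one of the $2K$ copies of a move $m$, with its pieces. The second consists of a vertex, with any one token and any one clone at that vertex. By the last paragraph, the configurations form a $\tO(p)$-bounded family. Each has at most $k^3$ vertices.

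For a configuration, let $a$ list all its vertices, and let $D=\{d_1,\dots,d_t\}$ be the union of its pieces. Let $M^-$ consist of the inner edges of its clones. Let $M^+$ consist of the outer edges of its clones, the edges of its tokens, and the move $m$ if it is an edge. Both are matchings. If the configuration does not come from a switch, then $V(M^+)=V(M^-)+D$. If it comes from a switch $P-P'$, the same holds outside the cluster of the switch. Inside that cluster, $M^-$ covers $P\setminus P'$ and $M^+$ covers $P'\setminus P$.

\emph{Gadgets.} Apply Proposition~\ref{prop:box} to $a$ and $d_1,\dots,d_t$. The copies $a_I$ with $I\ne\emptyset$ form a \emph{gadget}, which has two states. When it is \emph{off}, we use the copy of $M^+$ in $a_I$ for even $|I|$, and the copy of $M^-$ for odd $|I|$. When it is \emph{on}, we do the reverse.

Each copy of $d_i$ lies in exactly two of the tuples $a_I$, of opposite parity, and there are no other overlaps. So both states are matchings. They cover the same vertices, with two exceptions. First, $D$ is covered only when the gadget is on. Second, in each copy of the cluster of a switch, one state covers the copy of $P\setminus P'$ and the other covers the copy of $P'\setminus P$.

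All new vertices of a gadget are large over $a$. They are pairwise far, except within a copy of a switch. Embed all the gadgets by Lemma~\ref{lem:greedy}, using the uniform measure on the $G_a$-orbit of the tuple of new vertices. We allow only vertices far from $R$ and from all pieces.

\emph{Absorbing.} Given $Y$ as in (3), write $Y=\sum_{m\in\mc Q}y_mm$ with $|y_m|\le K$. For $Y=\emptyset$ take $y=0$. Turn on the gadgets of $K+y_m$ copies of each $m$. Among the pieces at $v$ that remain uncovered, the number of clones minus the number of tokens is
\[\sum_{m\in\mc Q}m(v)\big(2K-(K+y_m)-K\big)=-Y(v).\]
Pair each remaining clone at $v$ with a remaining token at $v$, and turn on the gadgets of these pairs. If $v\in Y$, one token is left over, and we use the edge it forms with $v$. Leave all other gadgets off. This defines $M_Y$.

Let $F$ be the union of the clusters that meet $R$, a piece or a gadget. It is $\tO(p)$-sparse. We define $U_F$ as follows. A cluster meeting $R_0$ keeps its random pattern. A cluster holding a copy of a switch receives the copy of $P$ or of $P'$, according as $M_\emptyset$ uses $M^-$ or $M^+$ there. Every other cluster of $F$ contains exactly one vertex of $R\cup V(M_\emptyset)$, and receives any pattern containing it. Then (2) holds. Defining $U_F'$ in the same way from the states used by $M_Y$ gives (3).
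\end{proof}

\section{Approximate covering}\label{sec:approx}

We use the following result of Ehard, Glock, and Joos.

\begin{theorem}[{\cite[Theorem 1.2]{EGJ20}}]\label{thm:EGJ}
Let $k\ge2$ and $\gamma=1/(100k^2)$, and let $\Delta$ be large. Consider a $k$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1/2}$, and an edge set $E'$ of size at most $\exp(\Delta^{\gamma^2})$. Given at most $\exp(\Delta^{\gamma^2})$ functions $f\colon E'\to\mb R_{\ge0}$, each with $f(E')\ge\Delta^{3/2}\max f$, there is a matching $M$ with $f(M)=(1\pm\Delta^{-\gamma})f(E')/\Delta$ for all of them.
\end{theorem}

\begin{proposition}\label{prop:approx}
In the setting of Proposition~\ref{prop:absorber}, there are a selection $U$ with $U\cap F=U_F$, and a matching inside $U_0=U\setminus(R\cup V(M_\emptyset))$ which covers all but a $p^{2k}$-sparse subset of $U_0$.
\end{proposition}
\begin{proof}
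Let $D_0=U_F\setminus(R\cup V(M_\emptyset))$, and call the clusters outside $F$ free. We first find edge weights $0\le w'=O(w)$, and probability distributions $w'(P)=(1+o(1))w(P)$ on the patterns of the free clusters, such that
\begin{equation}\label{eq:boost}
\sum_ew'(e)e=D_0+\sum_{P\text{ in a free cluster}}w'(P)P.
\end{equation}
Start with $w'=w$ on these patterns and on the edges avoiding $F$. For each $v\in D_0$, distribute weight $1$ over the edges meeting $F$ only in $v$, in proportion to $w$. Give the other edges weight $0$. As $F$ is sparse, the edges through any vertex that meet $F$ in another vertex have $w$-weight $o(1)$. So the error $z$ in \eqref{eq:boost} vanishes on $F$ and has $\|z\|_\infty=o(1)$. It lies in $\Lambda_{\mb R}$, by (S4) and Proposition~\ref{prop:absorber}(2).

Correct the weights using $Bz$, restricted to the moves avoiding $F$. A coefficient on a switch is realized by shifting weight between its two patterns. Weights change by a proportion $O(\|z\|_\infty)$. The new error still lies in $\Lambda_{\mb R}$ and vanishes on $F$. Elsewhere it comes only from edges meeting $F$, so its norm is $o(\|z\|_\infty)$. Iterating gives \eqref{eq:boost}.

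Now choose the patterns of the free clusters independently according to $w'$. This defines $U$. For $e\subseteq U_0$, put $w''(e)=w'(e)/\prod_{v\in e}\mb P[v\in U_0]$, which is $O(w(e))$. By \eqref{eq:boost} and Lemma~\ref{lem:typical}, whp every vertex of $U_0$ has $w''$-degree $1\pm L^{-\omega(1)}$.

Let $\Delta$ be a sufficiently large power of $L$, and keep each edge with probability $(\Delta-\Delta^{2/3})w''(e)$. Whp all degrees in $U_0$ lie in $[\Delta-2\Delta^{2/3},\Delta]$, and all codegrees are at most $2L^2$. Pad the edges to size $k$ with private dummy vertices. Apply Theorem~\ref{thm:EGJ} with the functions $f(e)=|e\cap O|$, where $O$ ranges over the large orbits in the definition of sparseness that have $|O\cap U_0|\ge p^{2k}|O|$. The matching misses only an $O(\Delta^{-\gamma})$ proportion of each such $O\cap U_0$, as required.
\end{proof}

\section{Final proof and corollaries}\label{sec:final}

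\begin{proof}[Proof of Proposition~\ref{prop:main}]
Apply Propositions~\ref{prop:absorber} and~\ref{prop:approx}, and let $M_1$ be the matching from the latter. Use Lemma~\ref{lem:greedy} to cover each remaining vertex $v$ of $U_0$ by an edge $e$ with $e\setminus\{v\}\subseteq R_0$. This is possible because $\theta=O(p^{2k})$ and $\alpha=\Omega(p^{k-1})$. Call the resulting matching $M_2$. The set
\[Y=U-V(M_\emptyset)-V(M_1)-V(M_2)\]
is contained in $R$, and it lies in $\Lambda$ by (S4). By Proposition~\ref{prop:absorber}(3), the edges of $M_Y$, $M_1$ and $M_2$ sum to the selection $U+U_F'-U_F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose that there are counterexamples with $C\to\infty$. Discard the unknowns of weight zero. Some edge unknown remains, since otherwise every cluster has the empty pattern, and $H$ has a perfect matching.

Let $V$ be the set of nonempty intersections of the remaining edges with clusters, grouped according to their cluster. Replace each remaining edge by the set of its intersections. The remaining patterns are subsets of $V$, by \eqref{eq:local}. We check the assumptions of Section~\ref{sub:setup}, with $2^k$ in place of $k$.

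Each element of $V$ has weight at most $1$, and some orbit of edges has weight at least $\delta N$. So $|V|=\Theta(N)$, and (S1) and (S3) follow. Let $S\ni u$ and $S'\ni v$ be two intersections of an edge. The pointwise stabilizer of the cluster of $u$ has index at most $k!$ in $G_u$. Hence $|G_SS'|\ge|G_uv|/(k\cdot k!)$, which gives (S2). The integer solution expresses a combination of patterns, with coefficient sum $1$ in each cluster, as an integer combination of edges. Such a combination differs from a selection by switches, which gives (S4).

Proposition~\ref{prop:main} now yields disjoint edges of $H$ whose intersections with each cluster form a pattern. By the definition of a pattern, they extend to a perfect matching. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose the instance is locally solvable. As above, we may assume that some edge is not contained in a cluster. Describe a $G$-invariant solution of \eqref{eq:local} by its sums over the orbits of unknowns, divided by $N$. These satisfy a system of bounded size with bounded integer coefficients. Its right-hand sides are zero or the sizes of the cluster orbits divided by $N$.

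These ratios have bounded denominators. This is clear if $G$ is transitive on vertices. If $G$ is transitive on edges, then the real solution is a fractional perfect matching, so each vertex orbit $O$ has $|O|/N=|e\cap O|/|e|$ for any edge $e$.

So only finitely many systems can arise, and each has a nonnegative solution of maximal support whose nonzero entries are at least some $\delta(k,\Phi)>0$. By averaging over $G$, this support contains the support of every nonnegative solution of \eqref{eq:local}. Theorem~\ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:factor}]
Clearly (3) implies (2), and (2) implies (1). Assume (1), and take single vertices as clusters. The constant weight $1/D$ shows that the instance is locally solvable. Let $u,v$ be distinct vertices of an edge $e$. By edge-transitivity, the $G_u$-orbit of $e$ has at least $D/k$ edges, and each of them meets $G_uv$. So $|G_uv|\ge(\log N)^C/k$, and Theorem~\ref{thm:main} gives (2).

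For (3), form a hypergraph on $(V(H)\times[D])\cup E(H)$, with edges $(e\times\{i\})\cup\{e\}$. It is $D$-regular, has the same maximum codegree as $H$, and has at most $2N^k$ vertices. The group $G\times\operatorname{Sym}(D)$ is transitive on its edges and has boundedly many orbits on tuples of each length. Let $y$ be a solution for (1). Use $y$ for each $i<D$, and $\mathbf 1-(D-1)y$ for $i=D$. This verifies (1) for the new hypergraph. So it has a perfect matching, which is the required partition.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:baranyai}]
Put $D_r=\qbinom{n-r}{s-r}_q$. The hypotheses give $D_r\mid D_{r-1}$ for $2\le r\le s$. Take a tree with its root at level $s$ and its leaves at level $1$, in which each node at level $r>1$ has $D_{r-1}/D_r$ children. Define a hypergraph whose vertices are the pairs $(t,X)$, where $t$ is a node at some level $r$ and $X$ is an $r$-space. For each leaf and each $s$-space $S$, take the edge consisting of all $(t,X)$ with $X\leqslant S$ and $t$ on the path from that leaf to the root.

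This hypergraph is $D_1$-regular, with codegrees $O(q^{-n}D_1)$. The product of $\mathrm{GL}_n(q)$ and the automorphism group of the tree satisfies the hypotheses of Corollary~\ref{cor:factor}. A perfect matching is exactly a nested partition of the required kind, so it remains to check (1).

By \cite{RCS89}, for each $1\le r<s$ there is a signed $r$-design, that is, an integer weighting $y_r$ of the $s$-spaces in which those containing any given $r$-space sum to $1$. Assign the all-ones weighting to the root. Suppose a node at level $r>1$ carries a signed $r$-design. In it, the weights above each $(r-1)$-space sum to $D_{r-1}/D_r$. Give $y_{r-1}$ to all its children but one, and give the remainder to the last child. Every child then carries a signed $(r-1)$-design. The weightings at the leaves give the required integer solution.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ban93} W. Banaszczyk, \emph{New bounds in some transference theorems in the geometry of numbers}, Math. Ann. 296 (1993).
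\bibitem{BEHW87} A. Blumer, A. Ehrenfeucht, D. Haussler, and M. K. Warmuth, \emph{Occam's razor}, Inform. Process. Lett. 24 (1987).
\bibitem{BGWZ20} J. Brakensiek, V. Guruswami, M. Wrochna, and S. \v{Z}ivn\'y, \emph{The power of the combined basic linear programming and affine relaxation for promise constraint satisfaction problems}, SIAM J. Comput. 49 (2020).
\bibitem{CH03} G. Cherlin and E. Hrushovski, \emph{Finite structures with few types}, Ann. of Math. Stud. 152, Princeton University Press, 2003.
\bibitem{CDLP13} K.-M. Chung, D. Dadush, F.-H. Liu, and C. Peikert, \emph{On the lattice smoothing parameter problem}, IEEE Conference on Computational Complexity, 2013.
\bibitem{DP24} M. Delcourt and L. Postle, \emph{Refined absorption: a new proof of the existence conjecture}, arXiv:2402.17855.
\bibitem{EGJ20} S. Ehard, S. Glock, and F. Joos, \emph{Pseudorandom hypergraph matchings}, Combin. Probab. Comput. 29 (2020).
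\bibitem{QSTS} \emph{Existence of $q$-analogs of Steiner triple systems}, arXiv:2612.48301.
\bibitem{GKLO23} S. Glock, D. K\"uhn, A. Lo, and D. Osthus, \emph{The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$}, Mem. Amer. Math. Soc. 284 (2023).
\bibitem{GJ73} J. E. Graver and W. B. Jurkat, \emph{The module structure of integral designs}, J. Combin. Theory Ser. A 15 (1973).
\bibitem{Kee14} P. Keevash, \emph{The existence of designs}, arXiv:1401.3665.
\bibitem{Kee18} P. Keevash, \emph{The existence of designs II}, arXiv:1802.05900.
\bibitem{Kee24} P. Keevash, \emph{A short proof of the existence of designs}, arXiv:2411.18291.
\bibitem{KSS22} P. Keevash, A. Sah, and M. Sawhney, \emph{The existence of subspace designs}, arXiv:2212.00870.
\bibitem{KLP17} G. Kuperberg, S. Lovett, and R. Peled, \emph{Probabilistic existence of regular combinatorial structures}, Geom. Funct. Anal. 27 (2017).
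\bibitem{LT91} M. Ledoux and M. Talagrand, \emph{Probability in Banach spaces}, Springer, 1991.
\bibitem{PS89} N. Pippenger and J. Spencer, \emph{Asymptotic behavior of the chromatic index for hypergraphs}, J. Combin. Theory Ser. A 51 (1989).
\bibitem{RCS89} D. K. Ray-Chaudhuri and N. M. Singhi, \emph{$q$-analogues of $t$-designs and their existence}, Linear Algebra Appl. 114/115 (1989).
\bibitem{Tsa12} T. Tsankov, \emph{Unitary representations of oligomorphic groups}, Geom. Funct. Anal. 22 (2012).
\bibitem{Wag00} F. O. Wagner, \emph{Simple theories}, Kluwer, 2000.
\bibitem{Wei25} C. Wei{\ss}, \emph{Nontrivial $t$-designs in polar spaces exist for all $t$}, Des. Codes Cryptogr. 93 (2025).
\bibitem{Wil73} R. M. Wilson, \emph{The necessary conditions for $t$-designs are sufficient for something}, Utilitas Math. 4 (1973).
\bibitem{Wil75} R. M. Wilson, \emph{An existence theory for pairwise balanced designs. III. Proof of the existence conjectures}, J. Combin. Theory Ser. A 18 (1975).
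\end{thebibliography}

\end{document}
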